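\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Second moment of Hecke $L$-functions]{Second moment of Hecke $L$-functions\\ over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the second moment on the critical line of the Dedekind zeta function, or of any Hecke $L$-function, of a number field of degree $n\geqslant 3$ is $O(T^{A_n+\eps})$ with $A_n=(n^2+n+2)/(3n+1)$. This improves on the exponents $n/2$ of Chandrasekharan--Narasimhan and $1+n/3$ of Heath-Brown. We deduce a new zero density estimate, with applications to the prime ideal and Chebotarev theorems in short intervals.
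\end{abstract}

\subjclass[2020]{Primary 11R42, 11L07; Secondary 11M26, 11R44}
\keywords{Dedekind zeta function, Hecke $L$-functions, moments, zero density, method of stationary phase}

\maketitle

\section{Introduction}

Much of what is known about the distribution of prime ideals in short intervals rests on mean values of $L$-functions along the critical line. Let $K$ be a number field of degree $n$. The Lindel\"of hypothesis predicts that the second moment of its Dedekind zeta function up to height $T$ is $O(T^{1+\eps})$, which is known only for $n\leqslant 2$. In higher degree, the classical estimate is
\begin{equation}
\label{CN}
\int_{-T}^{T}\big|\zeta_K\big(\tfrac12+it\big)\big|^2\dx t\ll T^{n/2+\eps},
\end{equation}
due to Chandrasekharan--Narasimhan \cite{CN}. It uses nothing about $\zeta_K$ except its functional equation and the size of its coefficients. Heath-Brown \cite{HB88} used exponential sums in $n$ variables to prove the Weyl bound
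\begin{equation}
\label{Weyl}
\zeta_K\big(\tfrac12+it\big)\ll (1+|t|)^{n/6+\eps},
\end{equation}
which S\"ohne \cite{Sohne} extended to Hecke $L$-functions. Integrating the square of \eqref{Weyl} replaces the exponent in \eqref{CN} by $1+n/3$, an improvement for $n\geqslant 7$. To our knowledge, $\min(n/2,1+n/3)$ has remained the best exponent available for a general field of degree $n\geqslant 4$.

More can be said when the $L$-function splits into factors of small degree. In the model case of $\zeta(s)^n$ with $n\geqslant 6$, Heath-Brown's twelfth moment \cite{HB78} and the Weyl bound give the exponent $n/3$; see \cite{dFP} for recent progress on these moments. In degree three, Dasgupta--Leung--Young \cite{DLY} obtained the exponent $\frac43$ for $L$-functions of cusp forms on $\mathrm{SL}_3(\mathbb{Z})$. Our main result requires no factorization and no hypothesis on the Galois group, and it is chiefly of interest for $n\geqslant 4$. Put
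\[
A_n:=\frac{n^2+n+2}{3n+1}=\frac n3+\frac29+\frac{16}{9(3n+1)}.
\]

\begin{thm}
\label{main}
Let $K$ be a number field of degree $n\geqslant 3$, and let $\chi$ be a unitary Hecke character of $K$. Then, for $T\geqslant 2$,
\[
\int_{-T}^{T}\big|L\big(\tfrac12+it,\chi\big)\big|^2\dx t\ll_{K,\chi,\eps}T^{A_n+\eps}.
\]
\end{thm}

We have $A_n<\min(n/2,1+n/3)$ for every $n\geqslant 3$. In degrees $4$, $5$, $6$, and $7$, the exponents $2$, $\frac52$, $3$, and $\frac{10}3$ become $\frac{22}{13}$, $2$, $\frac{44}{19}$, and $\frac{29}{11}$. These remain far from the conjectured value $1$.

Theorem~\ref{main} has consequences for zeros and for primes. Let $\mathcal N(\sigma,T,\chi)$ count the zeros $\beta+i\gamma$ of $L(s,\chi)$ with $\beta\geqslant\sigma$ and $|\gamma|\leqslant T$.

\begin{thm}
\label{density}
Let $K$ and $\chi$ be as in Theorem~\ref{main}. For every $\eps>0$ there is a constant $C$ such that, uniformly for $\frac12\leqslant\sigma\leqslant 1$ and $T\geqslant 2$,
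\[
\mathcal N(\sigma,T,\chi)\ll_{K,\chi,\eps}T^{(2A_n+\eps)(1-\sigma)}(\log T)^C.
\]
\end{thm}

\begin{thm}
\label{primes}
Let $E/F$ be a fixed Galois extension of number fields with group $\mathcal G$, and let $\mathcal C$ be a conjugacy class in $\mathcal G$. Suppose that $\mathcal C$ meets an abelian subgroup whose fixed field has degree $n\geqslant 3$ over $\Q$. Then, as $x\to\infty$,
\[
\sum_{\substack{x<\Nm\fp\leqslant x+y\\ \mathrm{Frob}_{\fp}=\mathcal C}}\log\Nm\fp\sim\frac{|\mathcal C|}{|\mathcal G|}\,y
\qquad\text{uniformly for}\quad x^{1-1/(2A_n)+\eps}\leqslant y\leqslant x,
\]
where $\fp$ runs over the primes of $F$ unramified in $E$.
\end{thm}

For $\zeta_K$, Heath-Brown \cite{HB77} proved Theorem~\ref{density} with $n$ in place of $2A_n$, and \eqref{Weyl} leads to $2+2n/3$. Estimates adapted to $\sigma$ near $1$ may be found in \cite{PS}. The case $E=F$ of Theorem~\ref{primes} is the prime ideal theorem in short intervals. For quartic and quintic fields, it lowers the exponents $\frac34$ and $\frac45$ that follow from \cite{HB77} to $\frac{31}{44}$ and $\frac34$. For Chebotarev classes, Balog--Ono \cite{BO} obtained the exponent $1-1/[E:\Q]$.

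Following the zero-free half-plane $\Real s>\frac78$ of \cite{OpenAI}, Liu \cite{Liu} has recently announced zero-free half-planes for Hecke $L$-functions over number fields. The half-plane $\Real s>\frac78$ allows intervals of length $x^{7/8+\eps}$ regardless of the degree. Theorem~\ref{primes} reaches shorter intervals than this when $n\leqslant 11$. We make no use of these results.

Our proof begins with Weyl differencing in $n$ dimensions, as in \cite{HB88}. As in \cite{HB78}, we then average a short second moment without first estimating it individually. We arrange this moment in the manner of Nunes \cite{Nunes} and Mili\'cevi\'c--White \cite{MW}, applying Poisson summation and grouping terms by the product of the shift and the dual variable. The additional ingredient is that averaging over $t$ confines this product to a thin neighborhood of a cone, in which lattice points can be counted accurately.

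\smallskip
\textbf{Overview:}
In this sketch, we suppress factors $T^\eps$ and take all coordinates of each variable to be of the same size. It suffices to consider sums $S(t)$ of $(\Nm\alpha)^{2\pi it}$ over lattice points $\alpha\in K\otimes\R$ of size $N$. We cut the range of summation into $G^n$ boxes of side $N/G$. Boxes on which the norm takes different values are almost orthogonal in the $t$-average, so the Cauchy--Schwarz inequality costs only $G^{n-1}$. The diagonal terms then contribute $TG^{n-1}$ to the second moment of $N^{-n/2}S(t)$.

Poisson summation expresses the remaining terms through a shift $h$ and a dual variable $j$; see Proposition~\ref{reduction}. The product $m=hj$ has size $T/G^2$. Relative to the diagonal, these terms amount to
\begin{equation}
\label{rough}
\Big(\frac GT\Big)^{n/2}\sum_{m}\bigg|\frac1T\int_{t\asymp T}e\bigg(2\sqrt t\,\Tr m^{1/2}+\frac{\Tr m^{3/2}}{12\sqrt t}\bigg)\dx t\bigg|,
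\end{equation}
where square roots are taken in each coordinate. With $Z=T/G^3$, the trivial bound for \eqref{rough} is $Z^{n/2}$. This forces $G=T^{1/3}$ and recovers the exponent $1+n/3$.

However, the integral is negligible unless the two terms of its phase can balance. This places $m$ within relative distance $G^{-2}$ of the cone $\Tr m^{1/2}=0$, and even then the integral typically saves $Z^{-1/2}$ (Lemma~\ref{t-average}). Proposition~\ref{cone} shows that the neighborhood of the cone contains no more than its share of lattice points. Hence \eqref{rough} is at most $Z^{(n-1)/2}G^{-2}$, which equals $1$ for $G=T^{(n-1)/(3n+1)}$. For this choice, $TG^{n-1}=T^{A_n}$.

\smallskip
\textbf{Notation:}
The letter $v$ runs over the archimedean places of $K$. We write $K_v=\R$ or $\C$, $n_v=[K_v:\R]$, and $K_\infty=\prod_vK_v$, and $|\cdot|$ is always the ordinary absolute value. For $x\in K_\infty$, we put
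\[
\Nm x=\prod_v|x_v|^{n_v},\qquad \Tr x=\sum_vn_v\Real x_v.
\]
We write $e(x)=e^{2\pi ix}$, and $e_v(z)=e(n_v\Real z)$ for $z\in K_v$. The lattice dual to a fractional ideal $\fa$ under the trace form is $\fa^\vee=\fa^{-1}\fd^{-1}$, where $\fd$ is the different.

The constants $\eps>0$ and $B>0$ are arbitrarily small and arbitrarily large, respectively, and may vary between occurrences. A quantity is \emph{negligible} if it is $O(T^{-B})$. Implied constants may depend on $K$, $\chi$, $\eps$, $B$, and on fixed ideals and cosets. They depend on a smooth weight only through its support and upper bounds for finitely many of its derivatives. We always assume that $T$ is sufficiently large.

\section{Preliminaries}

\subsection{Approximation by lattice sums}
For a fractional ideal $\fa$, an element $\alpha_0\in K$, a weight $w\in C_c^\infty(K_\infty^\times)$, and $N>0$, define
\begin{equation}
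\label{Sdef}
S(t):=\sum_{\alpha\in\alpha_0+\fa}w(\alpha/N)\,e(t\log\Nm\alpha).
\end{equation}
We will estimate these sums for all $N\ll T$, so a crude approximation to the $L$-function is enough.

\begin{lem}
\label{approx}
There are a weight $w$ and finitely many cosets $\alpha_0+\fa$, depending only on $K$ and $\chi$, such that for $T\leqslant t\leqslant 2T$,
\[
L\big(\tfrac12-2\pi it,\chi\big)\ll T^\eps+\sum_{\alpha_0+\fa}\sum_NN^{-n/2}|S(t)|.
\]
Here $N$ runs over $O(\log T)$ values, independent of $t$, with $1\ll N\ll T$.
\end{lem}

\begin{proof}
Fix a smooth function $V$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with Mellin transform $\widetilde V$. For $s=\frac12-2\pi it$,
\[
\sum_{\fn}\frac{\chi(\fn)}{(\Nm\fn)^s}V\Big(\frac{\Nm\fn}{T^n}\Big)=\frac1{2\pi i}\int_{(2)}L(s+z,\chi)\widetilde V(z)T^{nz}\dx z.
\]
Move the contour to $\Real z=-\frac12$. The residue at $z=0$ is $L(s,\chi)$, a possible pole of the $L$-function contributes negligibly, and the new integral is $O(T^\eps)$ by the convexity bound. Putting $V_1(x)=x^{-1/2}(V(x)-V(2x))$, we obtain
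\[
L(s,\chi)=\sum_{\substack{Y=2^{-k}T^n\geqslant 1/2\\ k\geqslant 0}}Y^{-1/2}\sum_{\fn}\chi(\fn)V_1(\Nm\fn/Y)\,e(t\log\Nm\fn)+O(T^\eps).
\]

Let $\fq$ be the modulus of $\chi$, and choose an integral ideal $\fc$ prime to $\fq$ in each ideal class. Every $\fn$ is of the form $\alpha\fc^{-1}$, with $\alpha\in\fc$ unique up to units. Moreover, $\chi(\fn)=\overline{\chi(\fc)}\chi_f(\alpha)\chi_\infty(\alpha)$, where $\chi_f$ is periodic modulo $\fq$ and $\chi_\infty$ is a unitary character of $K_\infty^\times$.

By Dirichlet's unit theorem, there is a smooth function $\Theta$ on $K_\infty^\times$, invariant under positive scalars and compactly supported modulo them, whose translates by units sum to $1$. We insert $\Theta(\alpha)$, sum over all nonzero $\alpha\in\fc$, and split the sum into classes modulo $\fa=\fc\fq$. This gives the claim with $N=(Y\Nm\fc)^{1/n}$ and $w(x)=\Theta(x)\chi_\infty(x)V_1(\Nm x)$.
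\end{proof}

\subsection{Ideal lattices}
After Lemma~\ref{approx}, the arithmetic of $K$ enters the proof of Theorem~\ref{main} only through the following two facts. It is important that the first holds for boxes of every shape.

\begin{lem}
\label{lattice}
Let $\fa$ be a fixed fractional ideal.
\begin{enumerate}
\item For all $X_v>0$ and $B\geqslant 3$,
\[
\sum_{0\neq\alpha\in\fa}\prod_v\Big(1+\frac{|\alpha_v|}{X_v}\Big)^{-B}\ll\prod_vX_v^{n_v}.
\]
\item Each $m\neq0$ has $O(T^\eps)$ representations $m=hj$ with $h\in\fa$, $j\in\fa^\vee$, and $|h_v|,|j_v|\leqslant T^2$ for all $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $X=\prod_vX_v^{n_v}$. Nonzero elements of $\fa$ have norm at least $\Nm\fa$. Thus the box $|\alpha_v|\leqslant X_v$ contains no nonzero lattice point if $X<\Nm\fa$. Also, distinct $\alpha,\beta\in\fa$ satisfy $\max_v|\alpha_v-\beta_v|/X_v\geqslant(\Nm\fa/X)^{1/n}$. By packing, the box therefore contains $O(X)$ nonzero lattice points in every case. Summing over the boxes with sides $2^{k_v}X_v$, $k_v\geqslant0$, proves (1).

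In (2), the integral ideal $h\fa^{-1}$ divides $m\fd$, whose norm is $T^{O(1)}$. This leaves $O(T^\eps)$ choices for it. For each choice, the possible $h$ differ by units $u$ with $\log|u_v|\ll\log T$ for all $v$, and there are $O((\log T)^n)$ such units.
\end{proof}

\subsection{Method of stationary phase}
The next lemma treats real and complex places together. It is the standard expansion with parameters \cite[Theorems 7.7.1, 7.7.5, and 7.7.6]{Hormander}, combined with a finite partition of unity. At a complex place, we note that the Hessian of $\Real f$ has determinant $-|f''|^2$ when $f$ is holomorphic.

\begin{lem}
\label{stationary}
Let $U\subseteq K_v$ be open and $a\in C_c^\infty(U)$. Let $f(u,p)\in K_v$ be smooth in $u\in U$ and a finite-dimensional parameter $p$, and holomorphic in $u$ if $K_v=\C$. Let $p$ range over a compact set on which $\partial_uf$ and $\partial_u^2f$ have no common zero in $U$. Then, uniformly in $p$ and $\lambda\geqslant1$,
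\[
\int_Ua(u)e_v\big(\lambda f(u,p)\big)\dx u=\lambda^{-n_v/2}\sum_{u_0}b(u_0,p,\lambda)\,e_v\big(\lambda f(u_0,p)\big)+O(\lambda^{-B}),
\]
where $u_0$ runs over the critical points of $f(\cdot,p)$. The amplitude $b$ vanishes except at the $O(1)$ critical points in the support of $a$. Along each branch $u_0=u_0(p)$, it is smooth in $p$, with derivatives bounded independently of $\lambda$.
\end{lem}

\subsection{Large values}
For Theorem~\ref{density}, we will need the discrete mean value theorem for Dirichlet polynomials and Huxley's large values theorem \cite{Huxley}; see also \cite[Chapter 9]{IK}. We record them as a single statement.

\begin{lem}
\label{large}
Let $Q=\sum_{m\leqslant P}|c_m|^2$. Suppose that $\big|\sum_{m\leqslant P}c_mm^{-it}\big|\geqslant V$ at $R$ points $t\in[-2T,2T]$, any two of which differ by at least $1$. Then
\[
R\ll\Big(QPV^{-2}+T\min\big(QV^{-2},\,Q^3PV^{-6}\big)\Big)(\log 2PT)^{O(1)}.
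\]
\end{lem}

\section{Localized second moment}
\label{local-sec}

From here through Proposition~\ref{mean square}, $S(t)$ is the sum \eqref{Sdef} with $1\ll N\ll T$ and a \emph{product weight} $w(x)=\prod_vw_v(x_v)$, where $w_v\in C_c^\infty(K_v^\times)$. We set
\begin{equation}
\label{parameters}
G:=T^{\frac{n-1}{3n+1}},\qquad H:=\frac NG,\qquad Z:=\frac T{G^3}=T^{\frac4{3n+1}}.
\end{equation}
For $n\geqslant3$, these parameters satisfy
\begin{equation}
\label{relations}
G^5\geqslant T,\qquad Z^{n/2}\leqslant T^{2/3},\qquad Z^{(n+1)/2}G=T,\qquad TG^{n-1}=T^{A_n}.
\end{equation}
Fix a smooth $W\geqslant0$, supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$. We write
\[
\langle f,g\rangle=\int_\R W(t/T)f(t)\overline{g(t)}\dx t,\qquad \|f\|^2=\langle f,f\rangle.
\]

\subsection{Cutting the sum into boxes}
Fix a real function $\phi\in C_c^\infty(K_\infty)$ of integral $1$, supported where all $|x_v|\leqslant\frac12$. Then
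\[
S=H^{-n}\int_{K_\infty}S_z\dx z,\qquad
S_z(t):=\sum_{\alpha\in\alpha_0+\fa}\phi\Big(\frac{\alpha-z}H\Big)w\Big(\frac\alpha N\Big)e(t\log\Nm\alpha).
\]
Only points $z$ with all $|z_v|\asymp N$ contribute, and each $\alpha$ occurring in $S_z$ satisfies $\log\Nm\alpha=\log\Nm z+O(1/G)$. Since $T/G\geqslant T^{2/3}$, the decay of the Fourier transform of $W$ shows that $\langle S_z,S_{z'}\rangle$ is negligible unless
\[
\log\Nm z'-\log\Nm z\ll1/G.
\]
For a given $z$, the relevant points $z'$ form a set of measure $O(N^n/G)$, as one sees by fixing all coordinates but one. The inequality $2|\langle S_z,S_{z'}\rangle|\leqslant\|S_z\|^2+\|S_{z'}\|^2$ now gives
\begin{equation}
\label{boxes}
\|S\|^2\ll 1+H^{-2n}\frac{N^n}G\int\|S_z\|^2\dx z=1+G^{n-1}H^{-n}\int\|S_z\|^2\dx z.
\end{equation}

Open the square on the right, writing the two variables as $\beta+h$ and $\beta$. The integral
\[
H^{-n}\int\phi\Big(\frac{\beta+h-z}H\Big)\phi\Big(\frac{\beta-z}H\Big)\dx z
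\]
is bounded and independent of $\beta$, and it vanishes unless all $|h_v|\leqslant H$. Hence \eqref{boxes} implies
\begin{equation}
\label{differenced}
\|S\|^2\ll1+G^{n-1}\sum_{\substack{h\in\fa\\ |h_v|\leqslant H}}|D(h)|,
\end{equation}
where
\[
D(h):=\int_\R W\Big(\frac tT\Big)\sum_{\beta\in\alpha_0+\fa}w\Big(\frac{\beta+h}N\Big)\overline{w\Big(\frac\beta N\Big)}\,e\big(t\log\Nm(1+h/\beta)\big)\dx t.
\]
Trivially, $D(0)\ll TN^n$.

\subsection{Passing to the dual sum}
For small $y\in K_v$, let
\[
\ell(y):=\log\frac{1+y/2}{1-y/2}=y+\frac{y^3}{12}+\cdots.
\]
In terms of $x=\beta+h/2$, the exponential in $D(h)$ equals $\prod_ve_v(t\ell(h_v/x_v))$, and $h_v/x_v\ll1/G$ on the support of the weights. We apply Poisson summation over $x\in\alpha_0+h/2+\fa$ and substitute $x=Nu$ in the Fourier integrals. This yields
\begin{equation}
\label{Poisson}
D(h)\ll TN^n\sum_{j\in\fa^\vee}|I(h,j)|,\qquad I(h,j):=\frac1T\int_\R W\Big(\frac tT\Big)\prod_vI_v(t)\dx t,
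\end{equation}
where, with $\eta_v=h_v/N$,
\begin{equation}
\label{Iv}
I_v(t):=\int_{K_v}w_v\Big(u+\frac{\eta_v}2\Big)\overline{w_v\Big(u-\frac{\eta_v}2\Big)}\,e_v\big(t\ell(\eta_v/u)+Nj_vu\big)\dx u.
\end{equation}
Inserting \eqref{Poisson} into \eqref{differenced} and recalling \eqref{relations}, we arrive at the following.

\begin{prop}
\label{reduction}
With the notation \eqref{parameters} and \eqref{Poisson},
\[
\int_T^{2T}|S(t)|^2\dx t\ll N^nT^{A_n}\bigg(1+\sum_{\substack{0\neq h\in\fa\\ |h_v|\leqslant H}}\ \sum_{j\in\fa^\vee}|I(h,j)|\bigg).
\]
\end{prop}

\section{Oscillatory integrals and lattice points}

In this section, we show that $I(h,j)$ is small unless $hj$ lies close to a certain cone, and we count the lattice points that do. Throughout, $h\neq0$ and $|h_v|\leqslant H$, and we write
\[
\lambda_v:=T|h_v|/N\leqslant T/G.
\]

\subsection{Evaluation of \texorpdfstring{$I(h,j)$}{I(h,j)}}
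The local integrals oscillate with the phase familiar from Atkinson's formula \cite{Atkinson}. For $\mu\in K_v$ with $\mu/\sqrt t$ small, define
\[
\Phi(t,\mu):=2t\operatorname{arsinh}\frac{\mu}{2\sqrt t}+\mu\sqrt{t+\mu^2/4},
\]
using principal branches. Taylor expansion gives
\begin{equation}
\label{Taylor}
\Phi(t,\mu)=2\mu\sqrt t+\frac{\mu^3}{12\sqrt t}+tF\Big(\frac\mu{\sqrt t}\Big),
\end{equation}
where $F$ is holomorphic near $0$ and $F(y)=O(|y|^5)$.

\begin{lem}
\label{local}
Let $T/2\leqslant t\leqslant3T$. Then
\begin{equation}
\label{local bound}
I_v(t)\ll(1+\lambda_v)^{-n_v/2}\Big(1+\frac{N|j_v|}{1+\lambda_v}\Big)^{-B},
\end{equation}
and $I_v(t)\ll(1+\lambda_v)^{-B}$ if $j_v=0$. Further, if $\lambda_v\geqslant1$, then
\begin{equation}
\label{local expansion}
I_v(t)=\lambda_v^{-n_v/2}\sum_{\substack{\mu\in K_v,\ \mu^2=h_vj_v\\ |\mu|\asymp\lambda_v/\sqrt T}}b_\mu(t)\,e_v\big(\Phi(t,\mu)\big)+O(\lambda_v^{-B}),
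\end{equation}
where $b_\mu^{(k)}(t)\ll_kT^{-k}$ for $k\geqslant0$.
\end{lem}

\begin{proof}
Write $\eta=\eta_v$, $\nu=Nj_v$, and $\lambda=\lambda_v+|\nu|$. The assertions are trivial if $\lambda<1$. Otherwise, the phase in \eqref{Iv} is $\lambda f(u)$, where
\[
f(u)=p_1\eta^{-1}\ell(\eta/u)+p_2u,\qquad p_1=t\eta/\lambda,\qquad p_2=\nu/\lambda.
\]
Here $|p_1|+|p_2|\asymp1$, the number $\eta$ is small, and $u$ lies in a fixed compact subset of $K_v^\times$. The function $f$ extends smoothly to $\eta=0$. Its derivatives
\[
f'(u)=p_2-\frac{p_1}{u^2-\eta^2/4},\qquad f''(u)=\frac{2p_1u}{(u^2-\eta^2/4)^2}
\]
have no common zero. Thus Lemma~\ref{stationary} applies with $p=(p_1,p_2,\eta)$. A critical point can lie in the support of the amplitude only if $|\nu|\asymp\lambda_v$, which proves the first two claims.

Let $u_0$ be such a critical point, and put $y=\eta/u_0$. Then $h_vj_v=\eta\nu=ty^2/(1-y^2/4)$. Therefore $\mu=\sqrt t\,y(1-y^2/4)^{-1/2}$ is a square root of $h_vj_v$ in $K_v$, and $|\mu|\asymp\lambda_v/\sqrt T$. Conversely, each such square root $\mu$ determines one branch of critical points, given by $y=\mu(t+\mu^2/4)^{-1/2}$. On this branch, the phase takes the value
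\[
t\ell(y)+\mu^2/y=\Phi(t,\mu).
\]
This proves \eqref{local expansion}. The bounds for $b_\mu^{(k)}$ hold because $t$ enters only through $p_1$, which is linear in $t$ with slope $O(1/T)$.
\end{proof}

We now carry out the integration over $t$, which links the different places.

\begin{lem}
\label{t-average}
Suppose that $\lambda_v\geqslant T^{1/5}$ for all $v$. Then
\[
I(h,j)\ll\prod_v\lambda_v^{-n_v/2}\sum_{\mu}\big(1+\sqrt T\,|\Tr\mu|\big)^{-1/2}+T^{-B},
\]
where the sum is over $\mu\in K_\infty$ with $\mu^2=hj$, $|\mu_v|\asymp\lambda_v/\sqrt T$, and $\sqrt T\,|\Tr\mu|\ll Z$.
\end{lem}

\begin{proof}
Insert \eqref{local expansion} into \eqref{Poisson}. The error terms are negligible. For each resulting $\mu=(\mu_v)$, substitute $t=T/s^2$ and use \eqref{Taylor}. Since $\mu_v/\sqrt T\ll1/G$, the last term in \eqref{Taylor} and all of its $s$-derivatives are $O(TG^{-5})$. This is $O(1)$ by \eqref{relations}, so the term may be absorbed into the amplitude. Apart from the factor $\prod_v\lambda_v^{-n_v/2}$, we are left with
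\[
\int g(s)\,e\Big(\frac{2\xi}s+cs\Big)\dx s,\qquad \xi=\sqrt T\,\Tr\mu,\qquad c=\frac{\Tr\mu^3}{12\sqrt T}\ll Z,
\]
where $g$ is supported on $s\asymp1$ and has bounded derivatives.

The second derivative of the phase is $4\xi/s^3$, so van der Corput's second derivative test bounds the integral by $O((1+|\xi|)^{-1/2})$. If $|\xi|$ exceeds a sufficiently large multiple of $Z$, the first derivative has size $|\xi|$ and the higher ones are $O(|\xi|)$. Repeated integration by parts then gives $O(Z^{-B})$, which is negligible.
\end{proof}

\subsection{Lattice points near a cone}
Lemma~\ref{t-average} leads us to count $m=\mu^2\in\fd^{-1}$ for which $\Tr\mu$ is small. In large degree, the region in question is thinner than the spacing of the lattice. We therefore use the Fourier method for lattice points near a curved hypersurface, which goes back to van der Corput and Hlawka \cite{Hlawka}. In our case, the Fourier transforms factor into Gaussian integrals.

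\begin{prop}
\label{cone}
Let $\delta>0$ and $P_v>0$, and put $P=\max_vP_v$. Then
\[
\#\big\{\mu\in K_\infty:\ \mu^2\in\fd^{-1},\ |\mu_v|\asymp P_v,\ |\Tr\mu|\leqslant\delta\big\}
\ll\frac\delta P\prod_vP_v^{2n_v}+\prod_v\Big(1+\frac{P_v}\delta\Big)^{n_v/2}.
\]
\end{prop}

\begin{proof}
Fix a nonnegative $\omega\in C_c^\infty(\R_{>0})$ such that $\omega(|\mu_v|/P_v)=1$ in the given ranges. For $r\in\R$, let
\[
E(r):=\sum_{m\in\fd^{-1}}\ \sum_{\mu^2=m}e(r\Tr\mu)\prod_v\omega\big(|\mu_v|/P_v\big).
\]
The Fej\'er kernel $\delta\int_{|r|\leqslant1/(2\delta)}(1-2\delta|r|)e(rx)\dx r$ is nonnegative, and it is $\gg1$ for $|x|\leqslant\delta$. Hence the required count is
\begin{equation}
\label{Fejer}
\ll\delta\int_{|r|\leqslant1/\delta}|E(r)|\dx r.
\end{equation}

The inner sum in $E(r)$ is a smooth, compactly supported function of $m\in K_\infty$. Poisson summation and the substitution $\mu_v=P_vz$ give
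\[
E(r)\ll\sum_{k\in\mathcal O_K}\prod_vP_v^{2n_v}\big|J_v(rP_v,k_vP_v^2)\big|,\qquad
J_v(a,b):=\int_{K_v}\omega(|z|)\,|2z|^{n_v}e_v(az-bz^2)\dx z.
\]
The phase of $J_v(a,b)$ has a critical point in the support only if $|a|\asymp|b|$. Lemma~\ref{stationary} with $\lambda=|a|+|b|$, or the trivial bound if $\lambda<1$, therefore shows that
\[
J_v(a,0)\ll(1+|a|)^{-B},\qquad J_v(a,b)\ll(1+|a|)^{-n_v/2}\Big(1+\frac{|b|}{1+|a|}\Big)^{-B}.
\]
We sum over $k\neq0$ by Lemma~\ref{lattice}(1) with $X_v=(1+|r|P_v)/P_v^2$, and obtain
\[
E(r)\ll(1+|r|P)^{-2}\prod_vP_v^{2n_v}+\prod_v(1+|r|P_v)^{n_v/2}.
\]
Substituting this into \eqref{Fejer} completes the proof.
\end{proof}

\section{Mean square estimates}

We can now show that the off-diagonal terms in Proposition~\ref{reduction} are essentially no larger than the diagonal.

\begin{prop}
\label{mean square}
Let $S(t)$ be as in \eqref{Sdef}, with a product weight $w$ and $1\ll N\ll T$. Then
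\[
\int_T^{2T}|S(t)|^2\dx t\ll N^nT^{A_n+\eps}.
\]
\end{prop}

\begin{proof}
We must show that the double sum in Proposition~\ref{reduction} is $O(T^\eps)$. By Lemmata~\ref{local} and \ref{lattice}(1), the terms with $j=0$ contribute
\[
\ll\sum_{0\neq h\in\fa}\prod_v\big(1+T|h_v|/N\big)^{-B}\ll(N/T)^n\ll1.
\]
By \eqref{local bound} and Lemma~\ref{lattice}(1), the terms with $N|j_v|>T^\eps(1+\lambda_v)$ for some $v$ are negligible in total. We divide the remaining terms into $O((\log T)^n)$ ranges
\[
\Lambda_v\leqslant1+\lambda_v<2\Lambda_v,\qquad 1\leqslant\Lambda_v\ll T/G.
\]
Denote the contribution of one such range by $\Sigma$, and put
\[
\Lambda=\max_v\Lambda_v,\qquad \Pi=\prod_v\big(\Lambda_v^{3/2}/T\big)^{n_v}.
\]

In this range, $m=hj$ is a nonzero element of $\fd^{-1}$ with $m_v\ll T^{\eps-1}\Lambda_v^2$. By the two parts of Lemma~\ref{lattice}, there are $O\big(T^\eps\prod_v(\Lambda_v^2/T)^{n_v}\big)$ pairs $(h,j)$. Thus \eqref{local bound} gives $\Sigma\ll T^\eps\Pi$. We have $\Lambda_v^{3/2}/T\ll Z^{1/2}$ for every $v$. If $\Lambda_v\leqslant2T^{1/5}$ for some $v$, it follows from \eqref{relations} that
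\[
\Pi\ll T^{-7/10}Z^{n/2}\leqslant1,
\]
which suffices.

Otherwise, $\lambda_v\geqslant T^{1/5}$ and $\lambda_v\asymp\Lambda_v$ for all $v$, and we apply Lemma~\ref{t-average}. By Lemma~\ref{lattice}(2), each $\mu$ arises from $O(T^\eps)$ pairs $(h,j)$. We group the $\mu$ into dyadic ranges $1+\sqrt T\,|\Tr\mu|\asymp\xi$, where $1\leqslant\xi\ll Z$. In each range, we count them by Proposition~\ref{cone} with $P_v=\Lambda_v/\sqrt T$ and $\delta\asymp\xi/\sqrt T$. This gives
\begin{align*}
\Sigma&\ll 1+T^\eps\prod_v\Lambda_v^{-n_v/2}\max_{1\leqslant\xi\ll Z}\xi^{-1/2}\bigg(\frac\xi\Lambda\prod_v\Big(\frac{\Lambda_v^2}T\Big)^{n_v}+\prod_v\Lambda_v^{n_v/2}\bigg)\\
&\ll T^\eps\big(1+Z^{1/2}\Pi/\Lambda\big).
\end{align*}
Finally, $\Lambda\ll T/G$ and \eqref{relations} imply that
\[
Z^{1/2}\Pi/\Lambda\leqslant Z^{1/2}\Lambda^{3n/2-1}T^{-n}\ll Z^{(n+1)/2}G/T=1.
\]
Hence $\Sigma\ll T^\eps$ in this case as well.
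\end{proof}

\section{Proofs of Theorems~\ref{main}--\ref{primes}}

\subsection{Proof of Theorem~\ref{main}}
Let $w$ be the weight in Lemma~\ref{approx}, and choose a product weight $w_0$ equal to $1$ on its support. By Fourier inversion,
\[
w(x)=\int_{K_\infty}\widehat w(y)\,w_0(x)e(\Tr xy)\dx y
\]
for a Schwartz function $\widehat w$. Each $w_0(x)e(\Tr xy)$ is a product weight with fixed support. For every fixed $k$, dividing its local factors by $(1+|y_v|)^k$ makes their first $k$ derivatives bounded uniformly in $y$. Thus Proposition~\ref{mean square} holds for this weight, with a constant that grows at most polynomially in $y$. By Minkowski's inequality, it also holds for $w$. Lemma~\ref{approx} now gives
\[
\int_T^{2T}\big|L\big(\tfrac12-2\pi it,\chi\big)\big|^2\dx t\ll T^{A_n+\eps}.
\]
Applying this to both $\chi$ and $\overline\chi$ and summing over dyadic ranges proves the theorem. \qed

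\subsection{Proof of Theorem~\ref{density}}
We use the classical method of zero detection; compare \cite{HB77} and \cite[Chapter 10]{IK}. There are $O(\log T)$ zeros in each unit range of ordinates up to $2T$. Since $A_n\geqslant\frac75$, the theorem is therefore trivial for $\sigma\leqslant\frac35$. For $\sigma>\frac35$, it suffices to bound the size of a set of zeros $\rho=\beta+i\gamma$ with $\beta\geqslant\sigma$ and $T\leqslant|\gamma|\leqslant2T$, whose ordinates differ by at least $1$.

Fix a small $\theta>0$, and put $X=T^\theta$ and $Y=T^{A_n+2\theta}$. Let $M(s)$ be the Dirichlet series of $1/L(s,\chi)$ truncated at $X$. Then
\[
L(s,\chi)M(s)=1+\sum_{m>X}c(m)m^{-s},\qquad|c(m)|\leqslant d_{2n}(m),
\]
and $M(\frac12+it)\ll X^{1/2}(\log T)^n$. Mellin inversion and a contour shift give
\[
e^{-1/Y}+\sum_{X<m\leqslant Y\log^2T}\frac{c(m)e^{-m/Y}}{m^\rho}
=\frac1{2\pi i}\int_{(1/2-\beta)}L(\rho+z,\chi)M(\rho+z)\Gamma(z)Y^z\dx z+o(1).
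\]
Here the pole at $z=0$ is cancelled by the zero $\rho$, and a possible pole of the $L$-function is negligible. For each $\rho$, either the integral or the sum must therefore be $\gg1$ in absolute value.

If the integral is large, the Cauchy--Schwarz inequality gives
\[
\int_\R\big|L\big(\tfrac12+i\gamma+iu,\chi\big)\big|^2e^{-|u|}\dx u\gg Y^{2\sigma-1}X^{-1}(\log T)^{-2n}.
\]
By Theorem~\ref{main}, the number of such zeros in our set is $\ll T^{A_n+\theta}XY^{1-2\sigma}=Y^{2-2\sigma}$.

If the sum is large, then some dyadic part $D<m\leqslant2D$, with $X\leqslant D\leqslant Y\log^2T$, is $\gg1/\log T$. We expand $(m/D)^{-\beta}$ in powers of $\log(m/D)$. The terms of order above $\log T$ are negligible, so for some $0\leqslant l\leqslant\log T$,
\[
\bigg|\sum_{\substack{D<m\leqslant2D\\ m\leqslant Y\log^2T}}c(m)e^{-m/Y}\big(\log(m/D)\big)^lm^{-i\gamma}\bigg|\gg\frac{D^\sigma}{\log T}.
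\]
There are $O(\log^2T)$ pairs $(D,l)$. Let $R$ count the zeros belonging to one of them.

Let $k\geqslant1$ be the least integer such that $P=D^k\geqslant Y^{1/2}$. Then $k\ll_\theta1$ and $P\leqslant Y\log^2T$. The $k$th power of our polynomial has length $O(P)$ and coefficients bounded by $d_{2nk}$. Lemma~\ref{large} thus yields
\[
R\ll\Big(P^{2-2\sigma}+T\min\big(P^{1-2\sigma},P^{4-6\sigma}\big)\Big)(\log T)^{O_\theta(1)}.
\]
Since $A_n\geqslant\frac43$, we have $T\leqslant Y^{3/4}$. Consequently,
\begin{align*}
TP^{1-2\sigma}&\leqslant Y^{5/4-\sigma}\leqslant Y^{2-2\sigma}&&\text{if }\sigma\leqslant\tfrac34,\\
TP^{4-6\sigma}&\leqslant Y^{11/4-3\sigma}\leqslant Y^{2-2\sigma}&&\text{if }\sigma\geqslant\tfrac34.
\end{align*}
In both cases, $R\ll Y^{2-2\sigma}(\log T)^{O_\theta(1)}$. The theorem follows on taking $\theta=\eps/4$. \qed

\subsection{Proof of Theorem~\ref{primes}}
We follow Deuring's reduction to abelian extensions. Let $\mathcal H$ be the given abelian subgroup, $K$ its fixed field, and $g\in\mathcal C\cap\mathcal H$. Orthogonality of characters gives
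\[
\mathbf 1_{\mathcal C}=\frac{|\mathcal C|}{|\mathcal G|}\sum_{\chi\in\widehat{\mathcal H}}\overline{\chi(g)}\operatorname{Ind}_{\mathcal H}^{\mathcal G}\chi.
\]
By Artin reciprocity, the Artin $L$-function of $\operatorname{Ind}_{\mathcal H}^{\mathcal G}\chi$ is a Hecke $L$-function $L(s,\chi)$ of $K$. It has a pole only when $\chi$ is trivial. We apply the truncated explicit formula \cite[Chapter 5]{IK} to each of these functions, and use the inequality $|(x+y)^\rho-x^\rho|\leqslant|\rho|\,yx^{\beta-1}$. For $2\leqslant T\leqslant x^{1/2}$, this gives
\begin{equation}
\label{explicit}
\sum_{\substack{x<\Nm\fp\leqslant x+y\\ \mathrm{Frob}_{\fp}=\mathcal C}}\log\Nm\fp-\frac{|\mathcal C|}{|\mathcal G|}\,y
\ll y\sum_{\chi\in\widehat{\mathcal H}}\ \sum_{|\gamma|\leqslant T}x^{\beta-1}+\frac{x\log^2x}T,
\end{equation}
where the inner sum is over the nontrivial zeros of $L(s,\chi)$. The last term also accounts for ramified primes and higher prime powers.

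We may assume that $\eps$ is small, and we take $T=x^{1/(2A_n)-\eps/2}$. The last term in \eqref{explicit} is then $o(y)$. The zeros with $\beta\leqslant\frac12$ contribute $O(yx^{-1/2}T\log T)=o(y)$. By Theorem~\ref{density}, there is a $\delta>0$ such that
\[
x^{\sigma-1}\mathcal N(\sigma,T,\chi)\ll x^{-\delta(1-\sigma)}(\log x)^C\qquad\big(\tfrac12\leqslant\sigma\leqslant1\big).
\]
For large $x$, the Vinogradov--Korobov zero-free region for Hecke $L$-functions \cite{Coleman} shows that every zero in \eqref{explicit} satisfies $\beta\leqslant1-(\log x)^{-3/4}$. Dividing the range of $\beta$ into intervals of length $1/\log x$, we find that the zeros with $\beta>\frac12$ contribute
\[
\ll y(\log x)^{C+1}\exp\big(-\delta(\log x)^{1/4}\big)=o(y).
\]
This proves Theorem~\ref{primes}. \qed

\end{document}
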